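\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\regime}[1]{\textbf{\textup{[#1]}}}
\newcommand{\cqed}{\renewcommand{\qedsymbol}{$\lrcorner$}}

\title{Representing OR Modulo Any Integer Needs Logarithmic Degree:\\ A Frobenius-type Criterion for Polynomial Congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To understand the power of counting modulo a composite number $m$, we study the degree that a polynomial needs to distinguish, modulo $m$, the all-zeroes input from all other points of $\{0,1\}^n$, i.e., to weakly represent OR. If $m$ has $r\ge 2$ distinct prime factors, the best lower bound so far is $\Omega((\log n)^{1/(r-1)})$ (Tardos and Barrington, Computational Complexity 1998).

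We remove the dependence of the exponent on $r$. For every fixed $m$ and every polynomial $P$ of degree $d$ on the Boolean cube, we prove the following:
\begin{enumerate}
\item After querying $2^{O(d)}$ variables, any congruence $P(x)\equiv b \pmod m$ is solvable if and only if it is solvable modulo each prime power dividing $m$.
\item Every residue that $P$ attains is attained on a $2^{-2^{O(d)}}$ fraction of the cube.
\item If $P$ weakly represents OR, then $d=\Omega(\log n)$.
\end{enumerate}

The last item improves the Tardos--Barrington bound for every $m$ with at least three distinct prime factors. Our approach follows the treatment of \textsc{SubsetSum} with precedence constraints by K\"unnemann and Marx (CCC 2020): we branch until all relevant layers of the instance are large, and then show that only arithmetic obstructions remain.
\end{abstract}

\section{Introduction}

Polynomials over prime fields are among the most successful tools for proving lower bounds in complexity theory. Much less is known when the modulus has several prime factors. The basic difficulty is that a congruence modulo $6$ on Boolean variables consists of a congruence modulo $2$ and a congruence modulo $3$ \emph{on the same variables}. Each of them is well understood in isolation, but they may interact. One would like to know how strong this interaction can be.

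The standard test case is the OR function. Here we ask for a polynomial whose value at the all-zeroes input differs, modulo $m$, from its value at every other point of $\{0,1\}^n$. If $m$ is a fixed prime power, this requires degree $\Omega(n)$. In contrast, Barrington, Beigel and Rudich~\cite{BBR94} showed that degree $O(n^{1/r})$ suffices if $m$ has $r$ distinct prime factors. Their polynomials underlie Grolmusz's set systems and Ramsey graphs~\cite{Grolmusz00} and, through these, locally decodable codes~\cite{Efremenko12} and private information retrieval schemes~\cite{DvirG16}.

On the lower bound side, Tardos and Barrington~\cite{TardosB98} proved that the degree must be $\Omega((\log n)^{1/(r-1)})$ for $r\ge2$. To our knowledge, this has not been improved since; see~\cite{BhowmickL15,Lee15,BGG19} for later accounts. Their bound is logarithmic for two primes, but deteriorates with each further prime: it is $\Omega(\sqrt{\log n})$ for $m=30$, and $\Omega(\sqrt[3]{\log n})$ for $m=210$. Bhowmick and Lovett~\cite{BhowmickL15} identified a barrier to proving \emph{super}logarithmic bounds, but this barrier says nothing about the range below $\log n$.

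This leaves the following question, which we answer in this paper: Can sufficiently many prime factors push the degree of OR below $\log n$, or is logarithmic degree necessary for every modulus?

\subsection{Our Results}

We begin with the notion of representation. It is the most permissive one in common use, so lower bounds for it also apply to the stricter ones.

\begin{defn}
A polynomial $P$ with integer coefficients \emph{weakly represents} a function $f:\{0,1\}^n\to\{0,1\}$ \emph{modulo $m$} if $P(x)\not\equiv P(y) \pmod m$ whenever $f(x)\ne f(y)$.
\end{defn}

Our main result is that logarithmic degree is always necessary.

\begin{thm}\label{thm:or}
For every $m\ge 2$, every polynomial that weakly represents $\OR_n$ modulo $m$ has degree $\Omega(\log n)$, where the implied constant depends only on $m$.
\end{thm}

In particular, the bound of~\cite{TardosB98} is not tight for any $r\ge 3$. We do not improve it for $r=2$, and the gap to the upper bound $O(n^{1/r})$ remains open.

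Theorem~\ref{thm:or} follows from a structural result about arbitrary polynomial congruences. It says that the interaction between different primes can be removed by a shallow decision tree.

\begin{thm}\label{thm:structure}
For every $m\ge2$ there is a constant $c$ with the following property. For every integer polynomial $P$ of degree at most $d$ on $\{0,1\}^n$, where $d\ge1$, there is a decision tree of depth at most $2^{cd}$ such that for every leaf subcube $C$ and every integer $b$, exactly one of the following holds.
\begin{enumerate}
\item \regime{Local obstruction} For some prime power $q$ dividing $m$, no $x\in C$ satisfies $P(x)\equiv b\pmod q$.
\item \regime{Many solutions} At least a $2^{-2^{cd}}$ fraction of all $x\in C$ satisfy $P(x)\equiv b \pmod m$.
\end{enumerate}
\end{thm}

Some branching is unavoidable even in trivial cases: $x_1\equiv 3 \pmod 6$ has a Boolean solution modulo $2$ and one modulo $3$, but none modulo $6$. The point of the theorem is that neither the depth nor the fraction of solutions depends on $n$, and that $r$ affects only the constant $c$. We obtain the following analogue of the Schwartz--Zippel lemma for composite moduli.

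\begin{thm}\label{thm:density}
Fix $m\ge 2$, and let $P$ be an integer polynomial of degree at most $d$, where $d\ge1$. If $P(x)\equiv b\pmod m$ has a solution in $\{0,1\}^n$, then at least a $2^{-2^{O(d)}}$ fraction of $\{0,1\}^n$ are solutions.
\end{thm}

\paragraph{Examples.} We mention three further consequences, all for fixed moduli.

\textbf{Sparsity:} A polynomial that weakly represents $\OR_n$ modulo $m$ has $n^{\Omega(\log n)}$ monomials (Corollary~\ref{cor:sparse}).

\textbf{Coprime moduli:} If a Boolean function is weakly represented in degree $d$ modulo two coprime integers, then it has a decision tree of depth $2^{O(d)}$ (Corollary~\ref{cor:coprime}).

\textbf{Solving congruences:} Deciding whether $P(x)\equiv b \pmod m$ has a Boolean solution is fixed-parameter tractable in the degree of $P$, by a deterministic algorithm (Corollary~\ref{cor:algo}).

\subsection{Technical Overview}

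\textbf{Large layers leave only arithmetic obstructions:}
Consider first a linear congruence $\sum_i w_ix_i\equiv b\pmod m$. If each weight occurs at least $m$ times, then there is a Boolean solution if and only if $\gcd(w_1,\dots,w_n,m)$ divides $b$. This condition can be checked for each prime separately. Weights that occur rarely involve only few variables, and we can branch on those.

K\"unnemann and Marx~\cite{KunnemannM20} showed that this pattern, familiar from the Frobenius coin problem, survives in the presence of dependencies between the items. To find a closed set of weight $k$ in a node-weighted DAG, they branch on vertices with heavy sets of descendants and on vertices in small layers. What remains is a \emph{Frobenius instance}, which is solvable if and only if the gcd of its weights divides $k$.

We take from their work this two-phase plan and the form of the criterion. In our setting the items are monomials, which depend on each other through shared variables, and the layers are given by the degrees. Their proof of the criterion adds up weights layer by layer and does not apply to polynomials, so we need a different argument for it.

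\textbf{Making the top layers large:}
By a standard application of Lucas' theorem, $P(x)\equiv b\pmod m$ is equivalent to a system $F_1(x)\ne0,\dots,F_r(x)\neq 0$, where $F_k$ is a polynomial of degree $D=O(d)$ over the $k$-th prime field. We call the top layer of $F_k$ large if it contains $T=2^{O(D)}$ pairwise disjoint monomials. If it is not large, then few variables hit all of its monomials, and branching on them lowers the degree of $F_k$. We thus arrive at systems in which each polynomial is constant or has a large top layer. Our criterion states that such a system is solvable unless one of its polynomials is identically zero.

\textbf{Adding one prime at a time:}
Tardos and Barrington eliminate a prime by passing to a cube, formed by blocks of variables, on which the corresponding polynomial is constant. Obtaining such a cube of dimension $t$ costs $t^{O(D)}$ variables. This loss compounds over the primes and leads to the bound $n\le 2^{O(D^{r-1})}$.

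We keep all variables and track a \emph{density} instead. Suppose that the set $V$ of solutions to the first $k$ conditions has density $e^{-\Lambda}$, and let $F=F_{k+1}$ have degree $j$. We pick a random $j$-dimensional box, conditioned on having all $2^j$ corners in $V$. The alternating sum of $F$ over the corners is a multilinear form $\Phi$ that depends only on the top layer of $F$. If $\Phi$ is non-zero, then some corner solves the first $k+1$ conditions. This step multiplies $\Lambda$ by only $2^{D+2}$, so all $r$ primes together cost a factor of $2^{O(rD)}$.

\textbf{Keeping the form alive:}
The main work is to show that $\Phi$ does not vanish once we condition on the corners lying in $V$. We substitute the $j$ directions of the box one after another, and show that each substitution preserves a constant fraction of the $T$ disjoint monomials. Each substitution amounts to evaluating many linear forms at a random point of a dense set, which is defined modulo the \emph{other} primes. Forms with many variables are nearly equidistributed on such a set by an estimate of Bourgain~\cite{Bourgain05}. Among the forms with few variables, only a small number can be strongly biased towards zero, since otherwise the set could not be dense.

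\subsection{Related work}

The closest earlier result is that of Tardos and Barrington~\cite{TardosB98}. Lee~\cite{Lee15} studied the complementary regime of quadratic polynomials and a growing modulus, using a dichotomy between low rank and equidistribution. Bhowmick and Lovett~\cite{BhowmickL15} showed that \emph{nonclassical} polynomials of degree $O(\log n)$ weakly represent OR, so arguments that extend to such polynomials cannot go beyond $\log n$. Brakensiek, Gopi and Guruswami~\cite{BGG19} related polynomial representations modulo composites to constraint satisfaction with a global modular constraint. For circuits of modular gates computing AND, strong lower bounds are known under symmetry assumptions~\cite{KawalekW25,Pago26}.

Logarithmic lower bounds for all fixed moduli were known for other functions, such as generalized inner product~\cite{Grolmusz95} and counting modulo a coprime number~\cite{CGPT06}. Gopalan, Lovett and Shpilka~\cite{GLS10} proved that a function that depends on all $n$ variables and has degree $o(\log n)$ over one prime field has degree $n^{1-o(1)}$ over any other; see also~\cite{SunSWWXZ20}. Corollary~\ref{cor:coprime} gives a weaker trade-off, but applies to weak representations and to composite moduli.

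Several of our tools are classical. The exponential sum estimate is due to Bourgain~\cite{Bourgain05} and Green, Roy and Straubing~\cite{GreenRS05}; see also~\cite{Chattopadhyay07}. The use of random boxes goes back to Babai, Nisan and Szegedy~\cite{BNS92}. Lowering the degree by querying maximal monomials is the Nisan--Smolensky argument (see~\cite{BuhrmanW02}). Chattopadhyay and Wigderson~\cite{ChattopadhyayW09} treat dense and sparse linear forms separately in their work on linear systems over composite moduli, as we do in Lemma~\ref{lem:linear}.

\subsection{Open Problems}

The central remaining problem is to prove a superlogarithmic lower bound for OR, even for $m=6$. Our proof pays a factor exponential in the degree in three places: the number of corners of a box, the exponential sum estimate, and the fraction of monomials that survive all substitutions.

Second, one may ask for the right bound in Theorem~\ref{thm:density}. The polynomials of~\cite{BBR94} show that the fraction of solutions can be as small as $2^{-\Omega(d^r)}$. Is it always at least $2^{-d^{O(1)}}$?

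Finally, does a logarithmic lower bound also hold for nonclassical polynomials? By~\cite{BhowmickL15}, it would be tight.

\section{Preliminaries}\label{sec:prelim}

We write $[n]\coloneqq\{1,\dots,n\}$ and $e_q(t)\coloneqq\exp(2\pi \mathrm{i} t/q)$. The logarithm $\log$ has base $2$. Constants hidden in asymptotic notation may depend on the moduli, but not on the degree or the number of variables. The \emph{density} of a subset of a finite set is its probability under the uniform distribution.

All variables range over $\{0,1\}$, so we take all polynomials to be multilinear. A multilinear polynomial over a field vanishes on the whole cube only if it is the zero polynomial. We identify a monomial with its set of variables, and the \emph{monomials of $F$} are those with a non-zero coefficient. Constant polynomials, including the zero polynomial, have degree $0$. A \emph{top monomial} of a non-constant polynomial $F$ is a monomial of $F$ of degree $\deg F$.

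A \emph{subcube} is obtained by fixing some variables. Restricting a polynomial to a subcube does not increase its degree. The leaves of a decision tree partition the cube into subcubes, and a leaf at depth $t$ has density $2^{-t}$.

\subsection{Standard Tools}

We need three known facts. We include their short proofs, in the form in which we use them. The first one turns a congruence modulo a prime power into a polynomial over a field.

\begin{lem}\label{lem:indicator}
Let $q$ be a power of a prime $p$, let $P$ be an integer polynomial of degree at most $d$, and let $b$ be an integer. There is a polynomial $F$ over $\F_p$ of degree at most $(q-1)d$ such that $F(x)=1$ if $P(x)\equiv b \pmod q$, and $F(x)=0$ otherwise.
\end{lem}
\begin{proof}
Reduce the coefficients of $P-b-1$ to $\{0,\dots,q-1\}$, and write the result as a sum $S=y_1+\dots+y_s$ of monomials, allowing repetitions and the constant monomial $1$. Since each $y_i$ takes values in $\{0,1\}$, the binomial coefficient $\binom{S(x)}{q-1}$ equals the elementary symmetric polynomial of degree $q-1$ in $y_1,\dots,y_s$. By Lucas' theorem, it is $1$ modulo $p$ if $S(x)\equiv-1\pmod q$, and $0$ modulo $p$ otherwise.
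\end{proof}

The second fact is that dense sets contain many boxes.

\begin{lem}\label{lem:box}
Let $V\subseteq\Omega_0\times\Omega_1\times\dots\times\Omega_j$ have density $\alpha$. Choose $x_0\in\Omega_0$ and $x_a^0,x_a^1\in\Omega_a$ for $a\in[j]$ uniformly and independently. With probability at least $\alpha^{2^j}$, all points $(x_0,x_1^{\eps_1},\dots,x_j^{\eps_j})$ with $\eps\in\{0,1\}^j$ lie in $V$.
\end{lem}
\begin{proof}
Let $\pi_a$ be the probability that all such points with $\eps_{a+1}=\dots=\eps_j=0$ lie in $V$, so that $\pi_0=\alpha$. Conditioned on all choices except $x_a^0$ and $x_a^1$, the event defining $\pi_a$ is the intersection of two independent copies of the event defining $\pi_{a-1}$. By Cauchy--Schwarz, $\pi_a\ge\pi_{a-1}^2$.
\end{proof}

The third fact says that a linear form modulo $p$ with many variables does not correlate with low-degree polynomials modulo a number coprime to $p$.

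\begin{lem}[\cite{Bourgain05,GreenRS05}]\label{lem:expsum}
Let $p$ be a prime, and let $q\ge1$ be an integer not divisible by $p$. Let $Q$ be an integer polynomial of degree at most $D$, and let $\ell$ be a linear form over $\F_p$ with at least $\sigma$ non-zero coefficients. For a uniformly random Boolean vector $u$, we have
\[ \bigl|\E_u\, e_q(Q(u))\,e_p(\ell(u))\bigr|\le(1-\gamma_D)^\sigma,\qquad\text{where }\gamma_D\coloneqq p^{-2}(q2^q)^{-D}. \]
\end{lem}
\begin{proof}
By conditioning on the other variables, we may assume that there are exactly $\sigma$ variables and that $\ell(u)=\sum_i a_iu_i$ with all $a_i\ne0$. Let $S$ denote the expectation. We use induction on $D$. For $D=0$, we have $|S|=\prod_i|\cos(\pi a_i/p)|\le(1-p^{-2})^\sigma$.

For $D\ge1$, take independent copies $u^1,\dots,u^q$ of $u$, so that
\[ S^q=\E\; e_q\Bigl(\sum_{h=1}^qQ(u^h)\Bigr)\,e_p\Bigl(\sum_{h=1}^q\ell(u^h)\Bigr). \]
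Let $K$ be the set of coordinates on which all $q$ copies agree. Each coordinate belongs to $K$ independently with probability $\theta\coloneqq2^{1-q}$. Condition on $K$ and on all entries outside $K$. The common restriction $v\in\{0,1\}^K$ of the copies is then uniformly distributed.

As a polynomial in $v$, each $Q(u^h)$ has the same terms of degree $D$, namely those terms of $Q$ of degree $D$ whose variables all lie in $K$. In the sum over $h$ their coefficients are divisible by $q$, so we may drop them. Furthermore, $\sum_h\ell(u^h)$ equals $\sum_{i\in K}qa_iv_i$ up to a constant, and $qa_i\neq0$ in $\F_p$. The inductive hypothesis yields
\[ |S|^q\le\E\,(1-\gamma_{D-1})^{|K|}=(1-\theta\gamma_{D-1})^\sigma. \]
The claim follows from $(1-\theta\gamma_{D-1})^{1/q}\le1-\theta\gamma_{D-1}/q\le1-\gamma_D$.
\end{proof}

\section{Criterion for Saturated Systems}\label{sec:criterion}

In this section, we characterize solvability for systems whose top layers are large. These systems play the role that Frobenius instances play in~\cite{KunnemannM20}. We fix distinct primes $p_1,\dots,p_r$ throughout the section.

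\begin{defn}
A polynomial is \emph{$T$-saturated} if it is constant or has at least $T$ pairwise disjoint top monomials. A \emph{saturated system with parameters $D,T$} consists of polynomials $F_1,\dots,F_r$ on a common set of variables such that for all $k\in[r]$,
\begin{enumerate}[label=(P\arabic*)]
\item $F_k$ is a polynomial over $\F_{p_k}$ of degree at most $D$, and
\item $F_k$ is $T$-saturated.
\end{enumerate}
A \emph{solution} of the system is a Boolean point $x$ with $F_k(x)\neq0$ for all $k\in[r]$.
\end{defn}

Clearly, there is no solution if some $F_k$ is the zero polynomial. We show that for large $T$, this is the only obstruction.

\begin{lem}\label{lem:criterion}
There is an integer $c_1$, depending only on $p_1,\dots,p_r$, such that the following holds for all $D\ge1$ and $T\ge2^{c_1D}$. A saturated system with parameters $D,T$ has a solution if and only if none of its polynomials is the zero polynomial. In this case, its solutions have density at least $\exp(-2^{3rD})$.
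\end{lem}

The proof adds the conditions one by one. For $0\le k\le r$, let
\[ V_k\coloneqq\{x\mid F_l(x)\neq0\text{ for all }l\in[k]\}. \]
The following lemma is the technical core of the paper.

\begin{lem}\label{lem:step}
There is an integer $c_0\ge1$, depending only on $p_1,\dots,p_r$, such that the following holds. Let $D\ge1$, $\Lambda\ge1$ and $0\le k<r$, and let each $F_l$ be a polynomial over $\F_{p_l}$ of degree at most $D$. Assume that $V_k$ has density at least $e^{-\Lambda}$, and that $F_{k+1}$ is non-constant and has $T\ge2^{c_0D}\Lambda^2$ pairwise disjoint top monomials. Then $V_{k+1}$ has density at least $\exp(-2^{D+2}\Lambda)$.
\end{lem}

We defer its proof to Sections~\ref{sec:linear} and~\ref{sec:general} and first derive the criterion.

\begin{proof}[Proof of Lemma~\ref{lem:criterion}]
Set $c_1\coloneqq c_0+6r$ and assume that no $F_k$ is the zero polynomial. Let $\Lambda_k\coloneqq2^{(D+2)k}$, and note that $1\le\Lambda_k\le2^{3rD}$ for $0\le k\le r$. We show by induction on $k$ that $V_k$ has density at least $e^{-\Lambda_k}$. The set $V_0$ is the whole cube. If $F_{k+1}$ is a non-zero constant, then $V_{k+1}=V_k$. Otherwise, we have $T\ge2^{c_1D}\ge2^{c_0D}\Lambda_k^2$, and Lemma~\ref{lem:step} gives the bound for $V_{k+1}$.
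\end{proof}

\subsection{Proof of Lemma~\ref{lem:step}: linear forms}\label{sec:linear}

We first consider a family of affine functions, each of which depends on a variable assigned to it. The functions may overlap arbitrarily and may even coincide. We show that a dense set that is uncorrelated with long linear forms can push only few of them towards zero.

\begin{lem}\label{lem:linear}
Let $p$ be a prime, $\sigma\ge1$ an integer and $\beta>0$. Let $U\subseteq\{0,1\}^T$ have density at least $\beta$, and assume that every linear form $\ell$ over $\F_p$ with at least $\sigma$ non-zero coefficients satisfies
\begin{equation}\label{eq:uncorrelated}
\bigl|\E_{u\in\{0,1\}^T}\,\mathbf{1}_U(u)\,e_p(\ell(u))\bigr|\le\beta/4.
\end{equation}
Let $I\subseteq[T]$, and for each $i\in I$, let $\ell_i$ be an affine function over $\F_p$ in which $u_i$ has a non-zero coefficient. Then all but at most $64\sigma\ln(3/\beta)$ indices $i\in I$ satisfy $\Pr_{u\in U}[\ell_i(u)\neq0]\ge1/4$.
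\end{lem}
\begin{proof}
Call $i\in I$ \emph{bad} if $\Pr_{u\in U}[\ell_i(u)=0]>3/4$. Let $I_0$ be the set of bad indices, which we may assume to be non-empty. If $\ell_i$ involves at least $\sigma$ variables, then so does $t\ell_i$ for each non-zero $t\in\F_p$, and \eqref{eq:uncorrelated} gives
\[ \Pr_{u\in U}[\ell_i(u)=0]=\frac1p\sum_{t\in\F_p}\E_{u\in U}\,e_p(t\ell_i(u))\le\frac1p+\frac14\le\frac34. \]
Thus, for every bad $i$, the function $\ell_i$ involves fewer than $\sigma$ variables.

Consider the graph on $I_0$ in which distinct $i,i'$ are adjacent if $u_{i'}$ occurs in $\ell_i$ or $u_i$ occurs in $\ell_{i'}$. It has at most $(\sigma-1)|I_0|$ edges, and hence average degree at most $2\sigma-2$. By Tur\'an's theorem, it has an independent set $J$ with $|J|\ge|I_0|/(2\sigma)$. Let $Y(u)$ be the fraction of indices $i\in J$ with $\ell_i(u)=0$. We compare the behavior of $Y$ on the whole cube and on $U$.

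Let $u$ be uniform on the whole cube, and condition on its coordinates outside $J$. Each $\ell_i$ with $i\in J$ then depends only on $u_i$, and takes two different values. Hence the events $\ell_i(u)=0$ are independent and have probability at most $1/2$. Hoeffding's inequality gives
\[ \Pr_{u\in\{0,1\}^T}[Y(u)\ge5/8]\le\exp(-|J|/32). \]
On the other hand, $\E_{u\in U}Y(u)>3/4$ since all indices in $J$ are bad. As $Y\le1$, this implies $\Pr_{u\in U}[Y(u)\ge5/8]\ge1/3$. We conclude that $\beta/3\le\exp(-|J|/32)$, and therefore $|I_0|\le2\sigma|J|\le64\sigma\ln(3/\beta)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:step}: general degree}\label{sec:general}

Write $V\coloneqq V_k$, $F\coloneqq F_{k+1}$, $p\coloneqq p_{k+1}$ and $q\coloneqq p_1\cdots p_k$, where $q=1$ if $k=0$. Note that $p$ does not divide $q$. With $\gamma_D$ as in Lemma~\ref{lem:expsum}, we set
\[ \eta\coloneqq\frac{4^{-D}}8,\qquad\beta\coloneqq\eta\exp(-2^D\Lambda),\qquad\sigma\coloneqq\Bigl\lceil\gamma_D^{-1}\bigl(r2^D+\ln(4/\beta)\bigr)\Bigr\rceil. \]
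We have $\ln(4/\beta)\le2^{D+2}\Lambda$ and $\gamma_D^{-1}=2^{O(D)}$, and thus $\sigma\le2^{O(D)}\Lambda$. Consequently, we can choose $c_0$, depending only on the primes, such that $T\ge2^{c_0D}\Lambda^2$ implies
\begin{equation}\label{eq:Tlarge}
64\sigma\ln(3/\beta)\le4\eta T.
\end{equation}

Let $j\coloneqq\deg F$, so $1\le j\le D$. Write the $T$ disjoint top monomials of $F$ as $v_{i,1}v_{i,2}\cdots v_{i,j}$ for $i\in[T]$. For $a\in[j]$, let $X_a\coloneqq\{v_{i,a}\mid i\in[T]\}$, and let $X_0$ consist of all remaining variables. For $a\in[j]$, we identify assignments to $X_a$ with vectors in $\{0,1\}^T$.

We choose a random box as in Lemma~\ref{lem:box}. That is, we choose one assignment $x_0$ to $X_0$ and two assignments $x_a^0,x_a^1$ to each $X_a$ with $a\in[j]$, uniformly and independently. The \emph{corners} of the box are the points $x^\eps\coloneqq(x_0,x_1^{\eps_1},\dots,x_j^{\eps_j})$ for $\eps\in\{0,1\}^j$. Let $\cB$ be the event that all corners lie in $V$. By Lemma~\ref{lem:box},
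\begin{equation}\label{eq:PrB}
\Pr[\cB]\ge\exp(-2^D\Lambda).
\end{equation}

Let $\kappa(i_1,\dots,i_j)$ be the coefficient of $v_{i_1,1}\cdots v_{i_j,j}$ in $F$, and define the multilinear form
\[ \Phi(g_1,\dots,g_j)\coloneqq\sum_{i_1,\dots,i_j\in[T]}\kappa(i_1,\dots,i_j)\,g_1(i_1)\cdots g_j(i_j)\qquad\text{for }g_1,\dots,g_j\in\F_p^T. \]
With $h_a\coloneqq x_a^1-x_a^0\in\F_p^T$ and $|\eps|\coloneqq\sum_a\eps_a$, we have
\begin{equation}\label{eq:alternating}
\sum_{\eps\in\{0,1\}^j}(-1)^{j-|\eps|}F(x^\eps)=\Phi(h_1,\dots,h_j).
\end{equation}
Indeed, a monomial that contains no variable from some $X_a$ with $a\in[j]$ cancels in the alternating sum. Since $\deg F=j$, every other monomial of $F$ has the form $v_{i_1,1}\cdots v_{i_j,j}$, and its alternating sum is $h_1(i_1)\cdots h_j(i_j)$.

We now substitute $h_1,\dots,h_j$ into $\Phi$ one at a time. Let $\mathbf{e}_i\in\F_p^T$ denote the $i$-th unit vector. For $0\le a\le j$ and $i\in[T]$, define
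\[ w_a(i)\coloneqq\Phi(h_1,\dots,h_a,\mathbf{e}_i,\dots,\mathbf{e}_i), \]
and let $N_a$ be the fraction of indices $i\in[T]$ with $w_a(i)\neq0$. We have $N_0=1$, since $w_0(i)=\kappa(i,\dots,i)$ is the coefficient of the $i$-th chosen monomial. At the other end, $w_j(i)$ does not depend on $i$, so $N_j$ is the indicator of the event $\Phi(h_1,\dots,h_j)\neq0$.

\begin{claim}\label{cl:survive}
For every $a\in[j]$, we have $\E[N_a\mid\cB]\ge\frac14\E[N_{a-1}\mid\cB]-2\eta$.
\end{claim}
\begin{proof}
Write $u\coloneqq x_a^1$, and let $z$ denote all other random choices. Let $U_z\subseteq\{0,1\}^T$ be the set of values of $u$ for which $\cB$ holds. Conditioned on $z$ and $\cB$, the vector $u$ is uniform on $U_z$. Call $z$ \emph{thin} if $U_z$ has density less than $\beta$. By~\eqref{eq:PrB},
\begin{equation}\label{eq:thin}
\Pr[z\text{ is thin}\mid\cB]\le\frac{\beta}{\Pr[\cB]}\le\eta.
\end{equation}

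Fix a $z$ that is not thin. We verify that $U_z$ satisfies~\eqref{eq:uncorrelated}. The corners with $\eps_a=0$ do not depend on $u$, and they lie in $V$ because $U_z$ is non-empty. Hence $\mathbf{1}_{U_z}(u)$ is the product of the indicators
\[ \mathbf{1}[F_l(x^\eps)\neq0]=1-\frac1{p_l}\sum_{t\in\F_{p_l}}e_{p_l}\bigl(tF_l(x^\eps)\bigr) \]
over all $l\in[k]$ and all $\eps$ with $\eps_a=1$. There are at most $r2^D$ factors. Each $F_l(x^\eps)$ is a polynomial of degree at most $D$ in $u$, and $p_l$ divides $q$. Expanding the product therefore expresses $\mathbf{1}_{U_z}$ as a linear combination of functions $e_q(Q(u))$, where each $Q$ is an integer polynomial of degree at most $D$. The absolute values of the coefficients in this combination sum to at most $2^{r2^D}$. By Lemma~\ref{lem:expsum} and the choice of $\sigma$, the left-hand side of~\eqref{eq:uncorrelated} is at most $2^{r2^D}\exp(-\gamma_D\sigma)\le\beta/4$, as required.

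The values $w_{a-1}(i)$ depend only on $h_1,\dots,h_{a-1}$, so they are determined by $z$. Let $I\coloneqq\{i\mid w_{a-1}(i)\neq0\}$, and note that $|I|=N_{a-1}T$. For each $i\in I$,
\[ w_a(i)=\Phi(h_1,\dots,h_{a-1},\,u-x_a^0,\,\mathbf{e}_i,\dots,\mathbf{e}_i) \]
is an affine function of $u$ in which the coefficient of $u_i$ is $w_{a-1}(i)\neq0$. By Lemma~\ref{lem:linear} and~\eqref{eq:Tlarge}, all but at most $4\eta T$ of these functions are non-zero with probability at least $1/4$ over $u\in U_z$. Thus,
\[ \E[N_a\mid z,\cB]\ge\tfrac14(N_{a-1}-4\eta)=\tfrac14N_{a-1}-\eta. \]
Finally, we average over $z$ conditioned on $\cB$. By~\eqref{eq:thin} and $0\le N_{a-1}\le1$, discarding the thin $z$ costs at most a further $\eta/4$.
\cqed\end{proof}

Applying Claim~\ref{cl:survive} for $a=1,\dots,j$, we obtain
\[ \Pr[\Phi(h_1,\dots,h_j)\neq0\mid\cB]=\E[N_j\mid\cB]\ge4^{-j}-2\eta\sum_{t\ge0}4^{-t}\ge4^{-D}-\frac{4^{-D}}3\ge\frac{4^{-D}}2. \]
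If $\cB$ holds and $\Phi(h_1,\dots,h_j)\neq0$, then by~\eqref{eq:alternating}, $F$ is non-zero at some corner. This corner lies in $V$, and hence in $V_{k+1}$. Without conditioning, each of the $2^j\le2^D$ corners is uniformly distributed on the cube. By a union bound and~\eqref{eq:PrB}, the density of $V_{k+1}$ is at least
\[ 2^{-D}\cdot\frac{4^{-D}}2\cdot\exp(-2^D\Lambda)\ge\exp\bigl(-(3D+1)-2^D\Lambda\bigr)\ge\exp(-2^{D+2}\Lambda), \]
where we used $3D+1\le2^{D+1}$ and $\Lambda\ge1$. This proves Lemma~\ref{lem:step}.\qed

\section{Arbitrary Congruences: Reduction to Saturated Systems}\label{sec:reduction}

In this section, we prove Theorems~\ref{thm:structure} and~\ref{thm:density}. We first show that branching on small top layers makes any collection of polynomials saturated.

\begin{lem}\label{lem:saturate}
Let $\mathcal{F}$ be a collection of $s$ polynomials of degree at most $D$ on a common set of variables, possibly over different fields, and let $T\ge1$ be an integer. There is a decision tree of depth at most $sD^2T$ such that on each leaf, the restriction of every $F\in\mathcal{F}$ is $T$-saturated.
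\end{lem}
\begin{proof}
We build the tree recursively. At the current subcube, we perform the following steps.

\emph{Step 1:} For each $F\in\mathcal{F}$ whose current restriction is non-constant, greedily choose an inclusion-maximal family $M_F$ of pairwise disjoint top monomials of this restriction.

\emph{Step 2:} If $|M_F|\ge T$ for all these $F$, make the current subcube a leaf.

\emph{Step 3:} Otherwise, pick some $F$ with $|M_F|<T$, query all variables of the monomials in $M_F$, and recurse on each outcome.

By Step 2, all restrictions on a leaf are $T$-saturated. It remains to bound the depth. Step 3 queries at most $DT$ variables. By maximality of $M_F$, every top monomial of the current restriction of $F$ contains a queried variable, so the degree of this restriction drops for every outcome. No other degree increases. The sum of all degrees is initially at most $sD$, so Step 3 is executed at most $sD$ times on each root-to-leaf path.
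\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Write $m=q_1\cdots q_r$, where $q_k$ is a power of the prime $p_k$ and the primes are distinct. For each $k\in[r]$ and each residue $b$ modulo $q_k$, Lemma~\ref{lem:indicator} gives a polynomial $F_{k,b}$ over $\F_{p_k}$ that is non-zero exactly when $P(x)\equiv b\pmod{q_k}$. These are $\sum_kq_k\le m$ polynomials of degree at most $D\coloneqq md$. We apply Lemma~\ref{lem:saturate} to them with $T\coloneqq2^{c_1D}$, where $c_1$ is the constant of Lemma~\ref{lem:criterion}. The resulting tree has depth at most $mD^2T=2^{O(d)}$.

Fix a leaf $C$ and an integer $b$. The restrictions of $F_{1,b},\dots,F_{r,b}$ to $C$ form a saturated system with parameters $D,T$. By the Chinese remainder theorem, its solutions are the points $x\in C$ with $P(x)\equiv b\pmod m$. If the restriction of some $F_{k,b}$ is the zero polynomial, then $q_k$ gives a local obstruction. Otherwise, by Lemma~\ref{lem:criterion}, the solutions form at least an $\exp(-2^{3rD})\ge2^{-2^{O(d)}}$ fraction of $C$. The two cases of the theorem exclude each other, since a solution modulo $m$ is a solution modulo every divisor of $m$.
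\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $x$ be a solution, and let $C$ be the leaf containing $x$ in the tree of Theorem~\ref{thm:structure}. Since $x\in C$, there is no local obstruction on $C$, so at least a $2^{-2^{cd}}$ fraction of $C$ are solutions. The leaf itself has density at least $2^{-2^{cd}}$. Hence the solutions have density at least $2^{-2^{cd+1}}$.
\end{proof}

The construction of the tree is effective, which gives the following algorithm.

\begin{cor}\label{cor:algo}
Fix $m\ge2$. Given an integer $b$ and an integer polynomial $P$ of degree $d\ge1$ as a list of terms, we can deterministically decide whether $P(x)\equiv b\pmod m$ has a Boolean solution in time $2^{2^{O(d)}}L^{O(1)}$, where $L$ is the input length.
\end{cor}
\begin{proof}
Each $F_{k,b}$ is an elementary symmetric polynomial of degree less than $m$ in $O(L)$ monomials, so we can expand it in time $L^{O(1)}$. The tree in the proof of Theorem~\ref{thm:structure} has $2^{2^{O(d)}}$ nodes, and Steps 1--3 take time $L^{O(1)}$ per node. By Lemma~\ref{lem:criterion}, there is a solution if and only if on some leaf, none of $F_{1,b},\dots,F_{r,b}$ restricts to the zero polynomial.
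\end{proof}

\section{Lower Bounds}\label{sec:lower}

In this section, we derive our lower bounds for weak representations. We start with OR and then turn to general Boolean functions.

\subsection{Lower bounds for OR}

\begin{proof}[Proof of Theorem~\ref{thm:or}]
Let $P$ have degree $d$ and weakly represent $\OR_n$ modulo $m$. Then $P$ is non-constant, so $d\ge1$. The congruence $P(x)\equiv P(0,\dots,0)\pmod m$ has exactly one Boolean solution. By Theorem~\ref{thm:density}, we obtain $2^{-n}\ge2^{-2^{O(d)}}$. Thus $n\le2^{O(d)}$, that is, $d=\Omega(\log n)$.
\end{proof}

A standard random restriction turns this into a bound on the number of monomials.

\begin{cor}\label{cor:sparse}
For every fixed $m\ge2$, every polynomial that weakly represents $\OR_n$ modulo $m$ has $n^{\Omega(\log n)}$ monomials.
\end{cor}
\begin{proof}
Let $n\ge4$, let the polynomial have $s$ monomials, and set $d\coloneqq\lfloor2\log s/\log n\rfloor$. Keep a uniformly random set of $t\coloneqq\lfloor\sqrt n\rfloor$ variables, and set all others to $0$. A monomial of degree greater than $d$ survives with probability at most $(t/n)^{d+1}\le n^{-(d+1)/2}<1/s$. Hence, for some choice of the variables, the restricted polynomial has degree at most $d$. It weakly represents $\OR_t$, so Theorem~\ref{thm:or} gives $d=\Omega(\log n)$, and thus $\log s=\Omega(\log^2n)$.
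\end{proof}

\subsection{Lower bounds for coprime moduli}

Finally, we show that only functions with shallow decision trees have low weak degree for two coprime moduli at once.

\begin{cor}\label{cor:coprime}
Fix coprime integers $m,m'\ge2$, and let $d\ge1$. If $f:\{0,1\}^n\to\{0,1\}$ is weakly represented by polynomials of degree at most $d$ both modulo $m$ and modulo $m'$, then $f$ is computed by a decision tree of depth $2^{O(d)}$.
\end{cor}
\begin{proof}
Let $P$ and $P'$ be the two representations. Applying the Chinese remainder theorem to their coefficients, we obtain a polynomial $R$ of degree at most $d$ with $R\equiv P\pmod m$ and $R\equiv P'\pmod{m'}$. Consider the tree given by Theorem~\ref{thm:structure} for $R$ and the modulus $mm'$. It suffices to show that $f$ is constant on each leaf $C$.

Let $x,y\in C$, and choose $b$ with $b\equiv P(x)\pmod m$ and $b\equiv P'(y)\pmod{m'}$. Every prime power $q$ dividing $mm'$ divides $m$ or $m'$, so at least one of $R(x)$ and $R(y)$ is congruent to $b$ modulo $q$. Thus there is no local obstruction, and some $z\in C$ satisfies $R(z)\equiv b\pmod{mm'}$. Now $P(z)\equiv P(x)\pmod m$ implies $f(z)=f(x)$, and $P'(z)\equiv P'(y)\pmod{m'}$ implies $f(z)=f(y)$. Hence $f(x)=f(y)$.
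\end{proof}

\end{document}
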